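\documentclass[a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath, amssymb, amsthm, mathrsfs, mathtools}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fct}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{clm}[thm]{Claim}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\sO}{\mathscr O}
\newcommand{\sT}{\mathscr T}
\newcommand{\sN}{\mathscr N}
\newcommand{\mm}{\mathfrak m}
\newcommand{\qq}{\mathfrak q}
\newcommand{\Omr}[1]{\Omega^{[1]}_{#1}}
\newcommand{\Xsg}{X_{\mathrm{sg}}}
\newcommand{\wt}{\widetilde}
\newcommand{\dd}{\mathrm d}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
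\DeclareMathOperator{\id}{id}

\title{Reflexive differentials of finite projective dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Reflexive differentials, projective dimension, local complete intersections, cotangent complex, Lipman--Zariski conjecture}
\subjclass[2020]{14B05, 13N05, 13D03, 14M10}

\begin{document}

\begin{abstract}
We prove that a complex variety whose sheaf of reflexive $1$-forms has finite projective dimension is a local complete intersection if and only if it is smooth in codimension two.
This covers all isolated singularities of dimension at least three, and it extends Flenner's theorem on the Lipman--Zariski conjecture from projective dimension zero to any finite projective dimension.
As an application, we confirm the Herzog--Vasconcelos conjecture for symplectic singularities.
\end{abstract}

\maketitle

\section{Introduction}

By a theorem of Ferrand~\cite{Fer67}, a complex variety $X$ is a local complete intersection exactly when its sheaf of K\"ahler differentials $\Omega^1_X$ has projective dimension at most one.
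In singularity theory and in birational geometry one mostly works instead with the double dual $\Omr X \coloneqq (\Omega^1_X)^{\vee\vee}$, the sheaf of \emph{reflexive} or \emph{Zariski differentials}.
If $X$ is normal, its sections are simply the $1$-forms on the smooth locus.
We are concerned with the following question: \emph{if $\Omr X$ has finite projective dimension, must $X$ be a local complete intersection?}

This finiteness condition was studied in 1980 by Platte~\cite{Pla80}, who showed that on a normal variety it forces the canonical sheaf to be invertible.
As far as we know, the stronger results in the literature all concern projective dimension zero.
In that case the tangent sheaf $\sT_X$ is locally free, and we are in the setting of the Lipman--Zariski conjecture.
Here $X$ is known to be smooth if it is smooth in codimension two.
This is due to van Straten and Steenbrink~\cite{SvS85} for isolated singularities and to Flenner~\cite{Fle88} in general.
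On the other hand, a singular normal surface with free tangent sheaf was recently constructed in~\cite{OAI26}.

For $\Omega^1_X$ in place of $\Omr X$, a positive answer was conjectured by Vasconcelos~\cite{Vas78}.
Avramov and Herzog~\cite{AH94} proved it in the graded case, and Briggs~\cite{Bri22} proved it for local rings without nontrivial evolutions.
See~\cite{Her25} for a survey.
The K\"ahler differentials come with a presentation by the Jacobian matrix of $X$.
No such presentation is available for $\Omr X$, which may be much larger than the image of $\Omega^1_X$.
Our main result answers the question for $\Omr X$ in any projective dimension: the only obstruction lies in codimension two.

\begin{thm}[Reflexive differentials of finite projective dimension] \label{main}
Let $X$ be a complex variety such that $\Omr X$ has finite projective dimension.
Then $X$ is normal, and the set of points where $X$ is not a local complete intersection is the union of the codimension two components of the singular locus.
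In particular, $X$ is a local complete intersection if and only if it is smooth in codimension two.
\end{thm}

We deduce Theorem~\ref{main} from a statement about arbitrary sheaves lying between the $1$-forms on $X$ and those on a resolution.
Write $\beta_i(N)$ for the $i$-th Betti number of a finitely generated module $N$ over a local ring.

\begin{thm}[Growth of Betti numbers] \label{growth}
Let $f \colon \wt X \to X$ be a resolution of a complex variety.
Let $\sN$ be a coherent sheaf on $X$ such that the pull-back map factors as
\[ \Omega^1_X \longrightarrow \sN \longrightarrow f_* \Omega^1_{\wt X}. \]
If $X$ is not a local complete intersection at the closed point $x$, then
\[ \limsup_{i \to \infty} \beta_i(\sN_x)^{1/i} > 1. \]
In particular, $\sN_x$ has infinite projective dimension.
\end{thm}

\subsection*{Corollaries}

For several standard classes of singularities, Theorem~\ref{main} becomes a complete characterization.
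The first case below includes normal isolated singularities of dimension at least three.

\begin{cor}[A criterion for complete intersections] \label{criterion}
Let $X$ be a normal complex variety which is smooth in codimension two, or log canonical, or has rational singularities.
Then the following are equivalent.
\begin{enumerate}
\item\label{crit.1} The sheaf $\Omr X$ has finite projective dimension.
\item\label{crit.2} The variety $X$ is a local complete intersection and smooth in codimension two.
\item\label{crit.3} We have $\Omega^1_X = \Omr X$, and this sheaf has projective dimension at most one.
\end{enumerate}
\end{cor}

The Herzog--Vasconcelos conjecture predicts that $\sT_X$ is locally free whenever it has finite projective dimension.
We do not settle that conjecture in general, but we obtain it for symplectic singularities in the sense of Beauville~\cite{Bea00}.

\begin{cor}[Symplectic singularities] \label{symplectic}
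Let $X$ be a complex variety with symplectic singularities.
If $\sT_X$ has finite projective dimension, then $X$ is smooth.
\end{cor}

\begin{rem}
The codimension two components in Theorem~\ref{main} do occur in every dimension $n \ge 2$.
If $S$ is the surface from~\cite{OAI26}, then $X = S \times \mathbb A^{n-2}$ has free $\Omr X$ and is singular in codimension two.
None of our proofs uses this example.
\end{rem}

\begin{rem}
The two maps in Theorem~\ref{growth} need not be injective or surjective.
So the theorem applies, on any variety, to $f_* \Omega^1_{\wt X}$, to $\Omega^1_X$ modulo torsion, and to $\Omega^1_X$ itself.
The last choice is the situation of Vasconcelos' conjecture.
It applies to $\Omr X$ whenever reflexive $1$-forms extend to $\wt X$.
This holds if $X$ is normal and smooth in codimension two~\cite{Fle88}, and also if $X$ has rational singularities~\cite{KS21}.
\end{rem}

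\begin{rem}
The proof combines two earlier ideas.
The first, from~\cite{SvS85, Fle88}, is to confront the extension of $1$-forms with the tangency of vector fields to the singular locus~\cite{Sei67}.
The second, due to Briggs~\cite{Bri22} and developed in~\cite{BI23}, is to lift a derivation with values in a module of finite projective dimension to a minimal model, and to exploit the finiteness in high degrees.
We use such a lift to put a connection on the pull-back of the cotangent complex to an arc.
The Betti numbers of $\sN_x$ bound the failure of this connection to commute with the differential.
\end{rem}

\section{Notation and basic facts}

A \emph{variety} is an integral separated scheme of finite type over $\C$.
We write $\Xsg$ for the singular locus of $X$, and we call $X$ \emph{smooth in codimension two} if every component of $\Xsg$ has codimension at least three.
A coherent sheaf has \emph{finite projective dimension} if all its stalks do.

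\begin{fct}[Locally free tangent sheaves] \label{LZ}
Let $X$ be a variety such that $\sT_X$ is locally free.
Then $X$ is normal~\cite[Thm.~3]{Lip65}.
It is smooth if it is a local complete intersection~\cite{Kae11}, or log canonical~\cite{Dru14, GK14}, or has rational singularities~\cite{KS21}.
\end{fct}

\begin{fct}[Extension of $1$-forms, \cite{Fle88}] \label{Flenner}
Let $X$ be a normal variety which is smooth in codimension two, and let $f \colon \wt X \to X$ be a resolution.
Then $f_* \Omega^1_{\wt X} = \Omr X$.
\end{fct}

Complexes are graded homologically, their differentials are denoted by $\partial$, and $|a|$ is the degree of a homogeneous element $a$.
Our reference for differential graded (dg) algebra is~\cite{Avr98}.

Let $R = \sO_{X,x}$ be the local ring at a closed point of a variety.
Write $R = P/I$, where $P$ is the localization of a polynomial ring $\C[z_1, \dots, z_e]$ at the origin.
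Let $\mm \subset P$ be the maximal ideal.

\begin{dfn}[Minimal models]
A \emph{minimal model} of $R$ over $P$ is a surjective quasi-isomorphism of dg $P$-algebras $A = P[Y] \to R$ with the following properties.
The algebra $A$ is free graded-commutative on a set $Y = \bigsqcup_{i \ge 1} Y_i$, where $Y_i$ is a finite set of variables of degree $i$, and $\partial(Y) \subset \mm A + (Y)^2$.
\end{dfn}

Minimal models exist, and for $i \ge 2$ the cardinality of $Y_i$ is the \emph{deviation} $\varepsilon_{i+1}(R)$; see~\cite[\S 7.2]{Avr98}.

\begin{fct}[{Growth of deviations, \cite[\S 8.2]{Avr98}}] \label{deviations}
If $R$ is not a complete intersection, then $\limsup_{i \to \infty} \varepsilon_i(R)^{1/i} > 1$.
\end{fct}

For Theorem~\ref{main} it would be enough to know that infinitely many deviations are nonzero, which is due to Gulliksen~\cite{Gul71}.

The dg module of differentials $\Omega_{A/P}$ is free as a graded $A$-module, with one basis element of degree $|y|$ for each $y \in Y$.

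\begin{fct}[Comparison with Hochschild homology] \label{Hochschild}
For every $R$-module $M$ and every $i \ge 2$, the module $H_i(M \otimes_A \Omega_{A/P})$ is a direct summand of $\Tor_{i+1}^{R \otimes_\C R}(R, M)$, functorially in $M$.
\end{fct}

Indeed, in characteristic zero the former module is the Andr\'e--Quillen homology $D_i(R/P; M)$; see~\cite[\S 9]{Qui70}.
For $i \ge 2$ it agrees with $D_i(R/\C; M)$ by the Jacobi--Zariski sequence.
The latter is a summand of Hochschild homology by~\cite[\S 8]{Qui70}; see also~\cite[\S 8.8]{Wei94}.

\begin{fct}[{Semifree resolutions, \cite[\S\S 1.3, 2.2]{Avr98}}] \label{semifree}
For every $R$-module $N$, there is a surjective quasi-isomorphism of dg $A$-modules $\pi \colon G \to N$ such that $G$ is free as a graded $A$-module, on a homogeneous basis in non-negative degrees.
The complex $R \otimes_A G$ is then a free resolution of $N$ over $R$.
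\end{fct}

Finally, we set $V \coloneqq \C[[t]]$ and write $v'$ for the derivative of $v \in V$.

\begin{dfn}[Connections]
A \emph{connection} on a complex of $V$-modules $L$ is a degree-preserving $\C$-linear map $\nabla \colon L \to L$ with $\nabla(v u) = v' u + v \nabla u$ for all $v \in V$ and $u \in L$.
We do not require $\nabla$ to commute with $\partial$.
The commutator $[\partial, \nabla] = \partial \nabla - \nabla \partial$ is a $V$-linear map of degree $-1$.
\end{dfn}

\section{Proof of Theorem~\ref{growth}}

The resolution will only be used to produce one suitable arc.
We therefore begin with a local statement.

\begin{prp}[Differentiation along an arc] \label{arc}
Let $R = \sO_{X,x}$ be the local ring at a closed point of a variety of dimension $n \ge 1$.
Let $\gamma \colon R \to V$ be a local $\C$-algebra homomorphism which sends the generic point of $\Spec V$ to the smooth locus of $X$.
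Suppose that there are a finitely generated $R$-module $N$, a $\C$-linear derivation $\delta \colon R \to N$ and an $R$-linear map $\lambda \colon N \to V$ such that
\[ \lambda(\delta a) = \gamma(a)' \qquad \text{for all $a \in R$.} \]
Then there is a constant $c$ such that
\[ \varepsilon_{i+1}(R) \le c \, \big( \beta_i(N) + \beta_{i+1}(N) \big) \qquad \text{for all $i > 2n$.} \]
\end{prp}

For the proof, fix a minimal model $A = P[Y] \to R$.
We also write $\gamma$ for the composition $A \to R \to V$, which vanishes in positive degrees and on boundaries.
Set
\[ L \coloneqq V \otimes_A \Omega_{A/P}, \]
and let $\dd \colon A \to L$ be induced by the universal derivation.
Then $L_0 = 0$, and $L_i$ is the free $V$-module with basis $\{ \dd y \mid y \in Y_i \}$.
We have
\begin{equation} \label{d rules}
\dd(P) = 0, \qquad \partial \dd = \dd \partial, \qquad \dd(ab) = \gamma(a) \, \dd b + \gamma(b) \, \dd a.
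\end{equation}
There are no signs in the last formula because $\gamma$ is concentrated in degree zero.
Since $\dd$ kills $(Y)^2$ and $\gamma(\mm) \subset tV$, the minimality of $A$ gives
\begin{equation} \label{minimal}
\partial L \subset tL.
\end{equation}

\begin{clm} \label{torsion}
There is an integer $c \ge 0$ such that $t^c H_i(L) = 0$ for all $i \ge 2n$.
\end{clm}

\begin{proof}
The ring $E \coloneqq R \otimes_\C R$ is essentially of finite type over $\C$, hence noetherian.
Let $\qq$ be the kernel of $E \to R \to V$.
By the assumption on $\gamma$, the ring $E_\qq$ is a local ring of the smooth locus of $X \times X$.
So it is regular of dimension at most $2n$.

Let $K$ be the $2n$-th syzygy of $R$ in a resolution by finitely generated free $E$-modules.
Then $K_\qq$ is free.
Hence there is an element $s \in E \setminus \qq$ such that multiplication by $s$ on $K$ factors through a free module.
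It follows that $s$ annihilates
\[ \Tor^E_{i+1}(R, V) = \Tor^E_{i+1-2n}(K, V) \qquad \text{for all $i \ge 2n$.} \]
On these modules, $s$ acts through its image in $V$, which is a unit times some power~$t^c$.
The claim now follows from Fact~\ref{Hochschild}.
\end{proof}

Choose $\pi \colon G \to N$ as in Fact~\ref{semifree}, with homogeneous basis $\{ g_j \}$.

\begin{clm} \label{lift}
There is a degree-preserving $\C$-linear chain map $D \colon A \to G$ such that
\[ D(ab) = a \, Db + (-1)^{|a||b|} \, b \, Da, \]
and such that $\pi D$ is the composition $A \to R \xrightarrow{\delta} N$.
\end{clm}

\begin{proof}
For each coordinate $z_k$, choose $Dz_k \in G_0$ lifting $\delta(z_k)$.
For $a \in P$, set $Da \coloneqq \sum_k \frac{\partial a}{\partial z_k} \, Dz_k$.
This defines $D$ in degree zero.

Suppose that $D$ has been defined on the dg subalgebra $P[Y_1, \dots, Y_{i-1}]$, and let $y \in Y_i$.
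Then $D(\partial y)$ is a cycle in $G_{i-1}$.
If $i = 1$, it is killed by $\pi$, because $\partial y \in I$.
As $\pi$ is a quasi-isomorphism, $D(\partial y)$ is a boundary for every $i \ge 1$.
Choose $Dy \in G_i$ with $\partial Dy = D(\partial y)$, and extend $D$ to $P[Y_1, \dots, Y_i]$ by the Leibniz rule.
The derivation $\partial D - D \partial$ vanishes on $P$ and on the variables, so it is zero.
\end{proof}

Put $\mu \coloneqq \lambda \pi \colon G \to V$.
This map vanishes in positive degrees, and it satisfies
\begin{equation} \label{mu rules}
\mu(ag) = \gamma(a) \mu(g), \qquad \mu \partial = 0, \qquad \mu(Da) = \gamma(a)'.
\end{equation}
Define a degree-preserving $\C$-linear map
\[ \sigma \colon G \to L, \qquad \sigma \Big( \sum_j a_j g_j \Big) \coloneqq \sum_j \mu(g_j) \, \dd a_j. \]
By~\eqref{d rules} and~\eqref{mu rules}, for all $a \in A$ and $g \in G$ we have
\begin{equation} \label{sigma rule}
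\sigma(ag) = \gamma(a) \, \sigma(g) + \mu(g) \, \dd a.
\end{equation}
Let $\nabla_0$ be the unique connection on $L$ with $\nabla_0(\dd y) = \sigma(Dy)$ for all $y \in Y$.
Set $\overline G \coloneqq V \otimes_A G$, and let $\overline D \colon L \to \overline G$ be the $V$-linear map with $\overline D(\dd y) = 1 \otimes Dy$ for all $y \in Y$.

\begin{clm} \label{formulas}
For every $a \in A$ of positive degree, we have
\[ \nabla_0(\dd a) = \sigma(Da) \qquad \text{and} \qquad \overline D(\dd a) = 1 \otimes Da. \]
In particular, $\partial \overline D = \overline D \partial$ on $L_i$ for all $i \ge 2$.
\end{clm}

\begin{proof}
By additivity, there are two cases to consider.
First let $a = by$, with $b \in P$ and $y \in Y$.
Then $\dd a = \gamma(b) \, \dd y$ and $Da = b \, Dy + y \, Db$.
Using~\eqref{sigma rule} and~\eqref{mu rules}, we get
\[ \sigma(Da) = \gamma(b) \, \sigma(Dy) + \mu(Db) \, \dd y = \gamma(b) \, \nabla_0(\dd y) + \gamma(b)' \, \dd y = \nabla_0(\dd a). \]
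Also $1 \otimes Da = \gamma(b) \otimes Dy = \overline D(\dd a)$.

Next let $a = a_1 a_2$, where both factors have positive degree.
Then $\dd a = 0$ and $1 \otimes Da = 0$.
Since $\gamma(a_k) = 0$ and $\mu(Da_k) = 0$ for $k = 1, 2$, formula~\eqref{sigma rule} shows that $\sigma(Da) = 0$ as well.

For the last assertion, let $y \in Y_i$ with $i \ge 2$.
Then $\partial y$ has positive degree, so $\overline D(\partial \dd y) = 1 \otimes D(\partial y) = \partial \overline D(\dd y)$.
\end{proof}

\begin{clm} \label{factor}
There is a $V$-linear map $\overline\kappa \colon \overline G \to L$ of degree $-1$ such that $\partial \overline\kappa = - \overline\kappa \partial$ and $[\partial, \nabla_0] = \overline\kappa \, \overline D$.
\end{clm}

\begin{proof}
Set $\kappa \coloneqq \partial \sigma - \sigma \partial \colon G \to L$.
Clearly $\partial \kappa = - \kappa \partial$.
For homogeneous $a \in A$ and $g \in G$, formula~\eqref{sigma rule} and the identities $\gamma \partial = 0$ and $\mu \partial = 0$ yield
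\begin{align*}
\partial \sigma(ag) & = \gamma(a) \, \partial \sigma(g) + \mu(g) \, \dd(\partial a), \\
\sigma \partial(ag) & = \sigma \big( (\partial a) g \big) + (-1)^{|a|} \sigma(a \, \partial g)
 = \mu(g) \, \dd(\partial a) + \gamma(a) \, \sigma(\partial g).
\end{align*}
The sign disappears because $\gamma(a) = 0$ unless $|a| = 0$.
Subtracting, we find that $\kappa(ag) = \gamma(a) \kappa(g)$.
So $\kappa$ induces a $V$-linear map $\overline\kappa$ on $\overline G$.

Now let $y \in Y$.
We have $\nabla_0(\dd \partial y) = \sigma(D \partial y)$.
For $|y| \ge 2$ this is Claim~\ref{formulas}, and for $|y| = 1$ both sides lie in $L_0 = 0$.
Therefore
\[ [\partial, \nabla_0](\dd y) = \partial \sigma(Dy) - \sigma(D \partial y) = \kappa(Dy) = \overline\kappa \, \overline D(\dd y). \]
Both $[\partial, \nabla_0]$ and $\overline\kappa \, \overline D$ are $V$-linear, so they are equal.
\end{proof}

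The resolution $G$ may be far from minimal.
We correct for this by changing the connection.

\begin{clm} \label{upper}
There is a connection $\nabla$ on $L$ such that for all $i \ge 2$, the map $[\partial, \nabla] \colon L_i \to L_{i-1}$ has rank at most $\beta_i(N)$.
\end{clm}

\begin{proof}
Let $F$ be the minimal free resolution of $N$ over $R$, and set $\overline F \coloneqq V \otimes_R F$.
By Fact~\ref{semifree}, the complexes $R \otimes_A G$ and $F$ are homotopy equivalent.
Hence there are $V$-linear chain maps $p \colon \overline G \to \overline F$ and $q \colon \overline F \to \overline G$, and a $V$-linear map $h \colon \overline G \to \overline G$ of degree one, such that $\id - qp = \partial h + h \partial$.
Define
\[ \nabla \coloneqq \nabla_0 + \overline\kappa h \overline D. \]
This is a connection, since the second summand is $V$-linear of degree zero.
On $L_i$ with $i \ge 2$, Claims~\ref{formulas} and~\ref{factor} give
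\[ [\partial, \nabla] = \overline\kappa \, \overline D - \overline\kappa (\partial h + h \partial) \overline D = \overline\kappa \, q \, p \, \overline D. \]
The right-hand side factors through $\overline F_i$, which is free of rank $\beta_i(N)$.
\end{proof}

The next claim bounds the same rank from below.

\begin{clm} \label{lower}
Let $r_i$ be the rank of $\partial \colon L_i \to L_{i-1}$, and let $c$ be as in Claim~\ref{torsion}.
For every connection $\nabla$ on $L$ and every $i > 2n$, we have
\[ r_i \le c \cdot \rk \big( [\partial, \nabla] \colon L_i \to L_{i-1} \big). \]
\end{clm}

\begin{proof}
By the elementary divisor theorem, there are bases $\{ u_a \}$ of $L_i$ and $\{ w_b \}$ of $L_{i-1}$ such that
\[ \partial u_a = t^{k_a} w_a \quad \text{for $a \le r_i$,} \qquad \partial u_a = 0 \quad \text{for $a > r_i$.} \]
Let $a \le r_i$.
By~\eqref{minimal}, we have $k_a \ge 1$.
As $L_{i-2}$ is torsion-free, $w_a$ is a cycle, and its homology class has annihilator $(t^{k_a})$.
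Thus $k_a \le c$ by Claim~\ref{torsion}.

Fix an integer $k$ with $1 \le k \le c$, and let $S_k \coloneqq \{ a \le r_i \mid k_a = k \}$.
For $a \in S_k$, we have
\[ [\partial, \nabla](u_a) = \partial(\nabla u_a) - t^k \nabla w_a - k t^{k-1} w_a. \]
If $b \in S_k$, then the coefficient of $w_b$ in any boundary is divisible by $t^k$.
So the submatrix of $[\partial, \nabla]$ with rows and columns indexed by $S_k$ has the form
\[ t^{k-1} \, ( - k \cdot \id + \, tB ) \]
for some matrix $B$ over $V$.
Its determinant is nonzero, because $k \ne 0$ in $\C$.
Hence the cardinality of $S_k$ is at most the rank of $[\partial, \nabla]$ on $L_i$.
Summing over $k$ proves the claim.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{arc}]
Let $i > 2n$.
By Claims~\ref{upper} and~\ref{lower}, we have $r_i \le c \, \beta_i(N)$ and $r_{i+1} \le c \, \beta_{i+1}(N)$.
By Claim~\ref{torsion}, the module $H_i(L)$ is torsion.
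Consequently
\[ \varepsilon_{i+1}(R) = \rk L_i = r_i + r_{i+1} \le c \, \big( \beta_i(N) + \beta_{i+1}(N) \big). \qedhere \]
\end{proof}

We can now prove Theorem~\ref{growth}.
Set $R \coloneqq \sO_{X,x}$ and $N \coloneqq \sN_x$.
Choose a closed point $\wt x \in f^{-1}(x)$, and a smooth curve germ through $\wt x$ which is not contained in $f^{-1}(\Xsg)$.
Completing the curve at $\wt x$ gives a local homomorphism $\wt\gamma \colon \sO_{\wt X, \wt x} \to V$.
Its composition $\gamma \colon R \to V$ with $f^*$ sends the generic point of $\Spec V$ to the smooth locus of $X$.

The derivation $a \mapsto \wt\gamma(a)'$ corresponds to a linear map $\Omega^1_{\wt X, \wt x} \to V$.
Let $\delta$ and $\lambda$ be the compositions
\[ \delta \colon R \longrightarrow \Omega^1_{X,x} \longrightarrow N \qquad \text{and} \qquad
\lambda \colon N \longrightarrow \big( f_* \Omega^1_{\wt X} \big)_x \longrightarrow \Omega^1_{\wt X, \wt x} \longrightarrow V. \]
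Then $\lambda(\delta a) = \gamma(a)'$ for all $a \in R$, so Proposition~\ref{arc} applies.
Since $R$ is not a complete intersection, Fact~\ref{deviations} shows that
\[ \limsup_{i \to \infty} \beta_i(N)^{1/i} \ge \limsup_{i \to \infty} \varepsilon_i(R)^{1/i} > 1. \]
This finishes the proof. \qed

\section{Proof of Theorem~\ref{main}}

Let $U \subset X$ be the open set where $\sT_X$ is locally free.
Let $W \subset X$ be the open set where $X$ is a local complete intersection.
Let $Z$ be the union of the codimension two components of $\Xsg$.
We need to show that $X$ is normal and that $W = X \setminus Z$.

\begin{clm} \label{depth two}
The set $U$ contains every point $\xi \in X$, closed or not, with $\depth \sO_{X,\xi} \le 2$.
In particular, it contains the generic points of $Z$.
\end{clm}

\begin{proof}
The dual of a finitely generated $\sO_{X,\xi}$-module has depth at least $\min \{ 2, \depth \sO_{X,\xi} \}$.
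This applies to $\Omr{X,\xi}$, which is therefore free by the Auslander--Buchsbaum formula.
Its dual $\sT_{X,\xi}$ is then free as well.
\end{proof}

\begin{clm} \label{normal}
The variety $X$ is normal.
\end{clm}

\begin{proof}
By Fact~\ref{LZ}, the open set $U$ is normal.
By Claim~\ref{depth two}, every local ring of $X$ of depth at most one is thus normal, hence a field or a discrete valuation ring.
This gives Serre's conditions $(R_1)$ and $(S_2)$.
\end{proof}

By Claim~\ref{normal}, the variety $X \setminus Z$ is normal and smooth in codimension two.
Fact~\ref{Flenner} allows us to apply Theorem~\ref{growth} to it, with $\sN = \Omr{X \setminus Z}$.
This sheaf has finite projective dimension, so $X \setminus Z \subset W$.

Conversely, $U \cap W$ is smooth by Fact~\ref{LZ}.
The generic points of $Z$ are singular points of $X$, and they lie in $U$ by Claim~\ref{depth two}.
So none of them lies in $W$.
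As $W$ is open, it is disjoint from $Z$. \qed

\section{Proof of Corollary~\ref{criterion}}

Assume~\eqref{crit.1}, and define $U$ and $Z$ as in the previous section.
If $X$ is log canonical or has rational singularities, then $U$ is smooth by Fact~\ref{LZ}.
Hence $Z = \emptyset$ by Claim~\ref{depth two}.
In the remaining case, $Z = \emptyset$ by assumption.
Now~\eqref{crit.2} follows from Theorem~\ref{main}.

Assume~\eqref{crit.2}.
Locally, embed $X$ in a smooth variety of dimension $e$, and let $m$ be its codimension.
The conormal sheaf is locally free, and the conormal sequence is left exact at the generic point of $X$.
Therefore we locally have an exact sequence
\begin{equation} \label{conormal}
0 \longrightarrow \sO_X^{\oplus m} \longrightarrow \sO_X^{\oplus e} \longrightarrow \Omega^1_X \longrightarrow 0.
\end{equation}
So $\Omega^1_X$ has projective dimension at most one.
As $X$ is Cohen--Macaulay, at every point $\xi \in \Xsg$ we get
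\begin{equation} \label{depth bound}
\depth \Omega^1_{X,\xi} \ge \dim \sO_{X,\xi} - 1 \ge 2.
\end{equation}
At all other points, $\Omega^1_X$ is locally free.
Hence it is reflexive, which proves~\eqref{crit.3}.
Finally, \eqref{crit.3} trivially implies~\eqref{crit.1}. \qed

\section{Proof of Corollary~\ref{symplectic}}

The symplectic form gives an isomorphism $\sT_X \cong \Omr X$, and symplectic singularities are rational~\cite[Prop.~1.3]{Bea00}.
By Corollary~\ref{criterion}, the variety $X$ is a local complete intersection, it is smooth in codimension two, and $\sT_X \cong \Omega^1_X$.
We finish as in~\cite[Prop.~1.4]{Bea00}.

Suppose that $X$ is singular, and let $\xi$ be a generic point of $\Xsg$.
By Kaledin's theorem~\cite[Thm.~2.3]{Kal06}, every component of $\Xsg$ has even codimension.
So $\dim \sO_{X,\xi} \ge 4$, and~\eqref{depth bound} shows that $\Omega^1_{X,\xi}$ has depth at least three.
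On the other hand, dualizing~\eqref{conormal} gives an exact sequence
\[ 0 \longrightarrow \sT_{X,\xi} \longrightarrow \sO_{X,\xi}^{\oplus e} \longrightarrow \sO_{X,\xi}^{\oplus m} \longrightarrow \Ext^1 \big( \Omega^1_{X,\xi}, \sO_{X,\xi} \big) \longrightarrow 0. \]
The last term has finite length, and it is nonzero because $\Omega^1_{X,\xi}$ has projective dimension exactly one.
By the depth lemma, $\sT_{X,\xi}$ has depth two.
This contradicts $\sT_X \cong \Omega^1_X$. \qed

\begin{thebibliography}{OAI26}

\bibitem[Avr98]{Avr98}
L.~L.~Avramov, \emph{Infinite free resolutions}, Six lectures on commutative algebra, Progr. Math., vol.~166, Birkh\"auser, Basel, 1998, pp.~1--118.

\bibitem[AH94]{AH94}
L.~L.~Avramov and J.~Herzog, \emph{Jacobian criteria for complete intersections. The graded case}, Invent. Math. \textbf{117} (1994), 75--88.

\bibitem[Bea00]{Bea00}
A.~Beauville, \emph{Symplectic singularities}, Invent. Math. \textbf{139} (2000), 541--549.

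\bibitem[Bri22]{Bri22}
B.~Briggs, \emph{Vasconcelos' conjecture on the conormal module}, Invent. Math. \textbf{227} (2022), 415--428.

\bibitem[BI23]{BI23}
B.~Briggs and S.~B.~Iyengar, \emph{Rigidity properties of the cotangent complex}, J. Amer. Math. Soc. \textbf{36} (2023), 291--310.

\bibitem[Dru14]{Dru14}
S.~Druel, \emph{The Zariski--Lipman conjecture for log canonical spaces}, Bull. Lond. Math. Soc. \textbf{46} (2014), 827--835.

\bibitem[Fer67]{Fer67}
D.~Ferrand, \emph{Suite r\'eguli\`ere et intersection compl\`ete}, C. R. Acad. Sci. Paris S\'er. A-B \textbf{264} (1967), A427--A428.

\bibitem[Fle88]{Fle88}
H.~Flenner, \emph{Extendability of differential forms on non-isolated singularities}, Invent. Math. \textbf{94} (1988), 317--326.

\bibitem[GK14]{GK14}
P.~Graf and S.~J.~Kov\'acs, \emph{An optimal extension theorem for $1$-forms and the Lipman--Zariski conjecture}, Doc. Math. \textbf{19} (2014), 815--830.

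\bibitem[Gul71]{Gul71}
T.~H.~Gulliksen, \emph{A homological characterization of local complete intersections}, Compositio Math. \textbf{23} (1971), 251--255.

\bibitem[Her25]{Her25}
J.~Herzog, \emph{Homological properties of the module of differentials}, with an appendix by B.~Briggs and S.~B.~Iyengar, arXiv:2502.14159.

\bibitem[Kal06]{Kal06}
D.~Kaledin, \emph{Symplectic singularities from the Poisson point of view}, J. Reine Angew. Math. \textbf{600} (2006), 135--156.

\bibitem[K\"al11]{Kae11}
R.~K\"allstr\"om, \emph{The Zariski--Lipman conjecture for complete intersections}, J. Algebra \textbf{337} (2011), 169--180.

\bibitem[KS21]{KS21}
S.~Kebekus and C.~Schnell, \emph{Extending holomorphic forms from the regular locus of a complex space to a resolution of singularities}, J. Amer. Math. Soc. \textbf{34} (2021), 315--368.

\bibitem[Lip65]{Lip65}
J.~Lipman, \emph{Free derivation modules on algebraic varieties}, Amer. J. Math. \textbf{87} (1965), 874--898.

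\bibitem[OAI26]{OAI26}
OpenAI, \emph{A singular normal affine surface with free tangent sheaf}, preprint, September 23, 2026, \texttt{github.com/openai/math}.

\bibitem[Pla80]{Pla80}
E.~Platte, \emph{Zur endlichen homologischen Dimension von Differentialmoduln}, Manuscripta Math. \textbf{32} (1980), 295--302.

\bibitem[Qui70]{Qui70}
D.~Quillen, \emph{On the (co-)homology of commutative rings}, Applications of categorical algebra, Proc. Sympos. Pure Math., vol.~17, Amer. Math. Soc., Providence, RI, 1970, pp.~65--87.

\bibitem[Sei67]{Sei67}
A.~Seidenberg, \emph{Differential ideals in rings of finitely generated type}, Amer. J. Math. \textbf{89} (1967), 22--42.

\bibitem[SvS85]{SvS85}
D.~van Straten and J.~Steenbrink, \emph{Extendability of holomorphic differential forms near isolated hypersurface singularities}, Abh. Math. Sem. Univ. Hamburg \textbf{55} (1985), 97--110.

\bibitem[Vas78]{Vas78}
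W.~V.~Vasconcelos, \emph{On the homology of $I/I^2$}, Comm. Algebra \textbf{6} (1978), 1801--1809.

\bibitem[Wei94]{Wei94}
C.~A.~Weibel, \emph{An introduction to homological algebra}, Cambridge Stud. Adv. Math., vol.~38, Cambridge University Press, Cambridge, 1994.

\end{thebibliography}

\end{document}
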